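\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}

\newcommand\R{\mathbb{R}}
\newcommand\norm[1]{\left\Vert #1 \right\Vert}
\newcommand\ip[2]{\left\langle #1, #2 \right\rangle}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\def\J{\mathcal{J}}
\def\U{\mathcal{U}}
\def\B{\mathcal{B}}
\def\W{\mathcal{W}}
\def\yb{\bar y}
\def\wb{\bar w}
\def\xb{\bar\xi}
\def\eps{\varepsilon}
\def\vp{\varphi}

\begin{document}

\title[Exact Controllability of Parabolic Obstacle Problems]{Exact Controllability of Parabolic Obstacle Problems with the Coincidence Set as a Control Parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the exact controllability to trajectories of the heat equation with an obstacle, by a control localized in an open set, in any dimension. The unknown coincidence set is encoded in a nonnegative coefficient, which is made a component of the control vector. We prove an estimate for the adjoint problem that is uniform in this coefficient. It follows that the parabolic Signorini problem, and the heat equation with any maximal monotone boundary law, are globally exactly controllable in arbitrarily short time. For an interior obstacle we prove local exact controllability to nondegenerate trajectories whose free boundary may be singular. With stationary nondegenerate data, global exact controllability in large time holds if and only if the control region meets every component of the stationary noncoincidence set.
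\end{abstract}

\maketitle

\section{Introduction and Statement of Main Results}

\subsection{Parabolic Obstacle Problems}
Let $D\subset\R^n$ be a bounded connected open set of class $C^1$, and let $\omega\subset D$ be open and nonempty. Consider the \emph{interior obstacle problem}
\begin{gather}
y_t-\Delta y=f+v\Ind_\omega+\xi\quad\text{in } D\times(0,T),\label{eq:I1}\\
y\ge\psi,\qquad \xi\ge0,\qquad \xi\,(y-\psi)=0\quad\text{in } D\times(0,T),\label{eq:I2}\\
y=0\quad\text{on }\partial D\times(0,T),\qquad y(\cdot,0)=y_0,\label{eq:I3}
\end{gather}
and the \emph{boundary obstacle problem}
\begin{gather}
y_t-\Delta y=f+v\Ind_\omega\quad\text{in } D\times(0,T),\label{eq:B1}\\
-\partial_\nu y\in\partial j(x,y)\quad\text{on }\partial D\times(0,T),\qquad y(\cdot,0)=y_0,\label{eq:B2}
\end{gather}
where $f,\psi,j$ are given, $j(x,\cdot)$ is convex, and $v$ is the control. If $j(x,\cdot)$ vanishes on $[\psi(x),\infty)$ and equals $+\infty$ elsewhere, then \eqref{eq:B2} is the Signorini, or thin obstacle, condition. Other choices describe thermostats, friction and Stefan--Boltzmann radiation. These are the basic parabolic variational inequalities \cite{DL,Fri}. In both obstacle problems the coincidence set $\{y=\psi\}$ and its boundary, the free boundary, are unknown.

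A \emph{trajectory} is a solution $\yb$ with $v=0$ and some initial value $\yb_0$. The problem of exact controllability to trajectories is to find, for another initial value $y_0$, a control such that
\begin{equation}\label{eq:goal}
y(\cdot,T)=\yb(\cdot,T).
\end{equation}

Without an obstacle this was solved in \cite{LR,FI}, and in a class of Lipschitz domains in \cite{AEWZ}. For parabolic variational inequalities, approximate controllability was studied in \cite{Dia} and stabilization to trajectories in \cite{KRR}. Exact controllability is listed as an open problem in \cite[\S7]{PZ}, where it is noted that the available results apply to penalized equations and that the passage to the limit is missing. For smooth boundary laws, local results and results in large time were proved in \cite{DFG}. Global controllability in any time was proved in \cite{FGGP} for laws growing more slowly than $|y|\log^{1/2}|y|$, which excludes radiation as well as every multivalued law. The closest results for free boundaries are local theorems for Stefan problems with a regular interface, in one dimension \cite{BFS} and in a periodic strip with surface tension \cite{GM}.

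Two difficulties stand in the way of these methods.
\begin{itemize}
\item Penalization produces potentials, or Robin coefficients, that tend to infinity. The constants in the usual Carleman estimates tend to infinity with them.
\item The free boundary may have singular points \cite{Sch,FRS}, so it cannot be flattened. The state is in general only directionally differentiable with respect to the control \cite{Chr}, so there is no linearized problem to invert.
\end{itemize}

Our formulation resembles the treatment of the inverse Stefan problem by Abdulla \cite{Abd} and by Abdulla and Goldfarb \cite{AG}. They place the free boundary in the control vector, next to the density of sources. Only linear problems in a prescribed geometry then have to be solved, and the cost functional is analyzed through its Fr\'echet differential, the adjoint problem and the optimality condition. Our control vector contains the coincidence set, which we represent by a coefficient $b\ge0$ instead of a graph. The main new step is Lemma~\ref{lem:obs}, an estimate for the adjoint problem that uses neither an upper bound for $b$ nor any regularity of it.

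Several ingredients are borrowed. Closing a linear controllability result by a fixed point follows \cite{FPZ,FZ}. The iteration in time is that of Lebeau and Robbiano \cite{LR}; see \cite{Mar} for a recent account. Propagation of smallness towards an unknown boundary by three-cylinder inequalities is a standard tool in inverse problems \cite{Ves}. The almost convexity of solutions is due to Caffarelli \cite{Caf}, and the shifted penalization to Ito and Kunisch \cite{IK}.

Section~\ref{sec:not} fixes the notation, Section~\ref{sec:ocp} formulates the auxiliary optimal control problem, and Section~\ref{sec:main} states the results. Section~\ref{sec:heur} explains the mechanism heuristically. In Section~\ref{sec:prel} we recall known estimates, describe the geometry of the noncoincidence set, and prove the estimate for the adjoint problem. The main results are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:concl} records what remains open.

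\subsection{Notation}\label{sec:not}
We write $\norm{\cdot}$ for the norm of $L^2(D)$, $B_\rho(x)$ for open balls, $a^\pm=\max(\pm a,0)$, and $d_0(x)=\dist(x,\R^n\setminus D)$. Controls belong to $L^\infty(\omega\times(0,T))$. The two problems are treated in parallel.
\begin{itemize}
\item \emph{Setting} (B) is \eqref{eq:B1}--\eqref{eq:B2}. Here $f\in L^2(D\times(0,T))$ and $y_0\in L^2(D)$. The function $j:\partial D\times\R\to[0,\infty]$ is Borel, and convex and lower semicontinuous in the second variable. We assume that
\[
\Phi(y)=\frac12\int_D|\nabla y|^2\,dx+\int_{\partial D}j(x,y)\,dS
\]
is finite for some $y\in H^1(D)$. A solution is a solution of $y'+\partial\Phi(y)\ni f+v\Ind_\omega$ in $L^2(D)$. We put $X=H^1(D)$, and $m$ is the surface measure on $\partial D$.
\item \emph{Setting} (I) is \eqref{eq:I1}--\eqref{eq:I3}. Here $f,\psi\in C^\infty(\R^{n+1})$, $\psi<0$ on $\partial D$, and initial values are functions in $L^2(D)$ lying above $\psi(\cdot,0)$. A solution has $y\in C([0,T];L^2)\cap L^2(0,T;H^1_0)$ and $\xi\in L^\infty$. We put $X=H^1_0(D)$, and $m$ is the Lebesgue measure on $D$. For a trajectory $(\yb,\xb)$ we write
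\[
\wb=\yb-\psi,\qquad g=\psi_t-\Delta\psi-f,\qquad\text{so that}\qquad \wb_t-\Delta\wb=-g+\xb .
\]
\end{itemize}

\subsection{Optimal Control Problem}\label{sec:ocp}
Fix $t_1<t_2$, $z_0\in L^2(D)$, $M\ge0$, and bounded measurable functions $0\le b_-\le b_+$. Consider the functional
\begin{equation}\label{eq:J}
\J(v,b)=\norm{z(t_2;v,b)}^2
\end{equation}
on the control set $\U\times\B$, where
\[
\U=\{v\in L^\infty(\omega\times(t_1,t_2)):|v|\le M\},\qquad
\B=\{b\in L^\infty(dm\,dt):b_-\le b\le b_+\}.
\]
The state $z=z(\cdot\,;v,b)\in L^2(t_1,t_2;X)\cap H^1(t_1,t_2;X')$ solves the linear problem
\begin{equation}\label{eq:state}
\ip{z_t}{\zeta}+\int_D\nabla z\cdot\nabla\zeta\,dx+\int bz\zeta\,dm=\int_\omega v\zeta\,dx\quad(\zeta\in X),\qquad z(t_1)=z_0 .
\end{equation}
Thus $b$ is a Robin coefficient in setting (B) and a potential in setting (I).

\begin{defn}
A function $\vp$ in the same space as $z$ solves the adjoint problem if
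\begin{equation}\label{eq:adj}
-\ip{\vp_t}{\zeta}+\int_D\nabla \vp\cdot\nabla\zeta\,dx+\int b\vp\zeta\,dm=0\qquad(\zeta\in X).
\end{equation}
\end{defn}

\subsection{Statement of Main Results}\label{sec:main}

\begin{thm}[Boundary Obstacle: Global Controllability]\label{thm:B}
There is a constant $C$, depending only on $D$ and $\omega$, with the following property. In setting {\rm(B)}, for every $0<T\le1$, every $j$ and $f$, and all $y_0,\yb_0\in L^2(D)$, there is a control for which \eqref{eq:goal} holds and
\[
\norm{v}_{L^\infty}\le e^{C/T^7}\norm{y_0-\yb_0}.
\]
\end{thm}

Larger times are covered by continuing with $v=0$. No growth condition is imposed on $j$. By contrast, an absorption term $|y|^{p-1}y$ with $p>1$ in the interior destroys global controllability in a fixed time \cite{FZ}.

For the interior obstacle we need to single out one type of free boundary point.

\begin{defn}
A point of $\{\wb=0\}$ is a \emph{collapse point} if it is a limit of points $(x_k,t_k)\in\{\wb>0\}$ with $\limsup\Delta\wb(x_k,t_k)\le0$.
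\end{defn}

The model is $\wb=g\,(t_0-t)^+$ with constant $g$, where a whole region reaches the obstacle at once.

\begin{thm}[Interior Obstacle: Local Controllability]\label{thm:loc}
Let $\yb$ be a trajectory in setting {\rm(I)}. Suppose that for some $t_0\in(0,T)$
\begin{itemize}
\item[(i)] $g(\cdot,t_0)>0$ on $\{\wb(\cdot,t_0)=0\}$;
\item[(ii)] every component of $\{x\in D:\wb(x,t_0)>0\}$ meets $\omega$;
\item[(iii)] there is no collapse point at time $t_0$.
\end{itemize}
Then there are $\delta,C>0$ such that, whenever $\norm{y_0-\yb_0}\le\delta$, some control with $\norm{v}_{L^\infty}\le C\norm{y_0-\yb_0}$ achieves \eqref{eq:goal}.

Condition {\rm(iii)} follows from {\rm(i)} if $\wb_t\ge0$. If $n\le2$, then for every trajectory it holds at almost every time at which {\rm(i)} holds.
\end{thm}

Condition (i) is the usual nondegeneracy assumption of the regularity theory. The free boundary is not assumed to be smooth, or to have finitely many components.

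\begin{thm}[Interior Obstacle: Global Controllability]\label{thm:glob}
In setting {\rm(I)}, let $f$ and $\psi$ be independent of $t$. Let $y_\infty$ be the stationary solution, and suppose that $g>0$ on $\{y_\infty=\psi\}$. The following are equivalent.
\begin{itemize}
\item[(a)] Every component of $\{x\in D:y_\infty>\psi\}$ meets $\omega$.
\item[(b)] Every initial value close enough to $y_\infty$ in $L^2(D)$ can be steered to $y_\infty$ in some finite time.
\item[(c)] There is $C$ such that \eqref{eq:goal} can be achieved for all $y_0,\yb_0$ and all
\[
T\ge C\log(2+\norm{y_0}+\norm{\yb_0}).
\]
\end{itemize}
If $\omega$ is not dense in $D$, the logarithmic order of the time in {\rm(c)} cannot be improved.
\end{thm}

\begin{cor}[Boundary Control]\label{cor:bdry}
Let $\Gamma\subset\partial D$ be relatively open. Theorem~\ref{thm:loc} and the implication {\rm(a)}$\Rightarrow${\rm(c)} hold with a bounded Dirichlet control supported in $\Gamma$ in place of $v$, if ``meets $\omega$'' is replaced by ``has a point of $\Gamma$ on its boundary''.
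\end{cor}

\section{Heuristic Derivation of the Estimate for the Adjoint Problem}\label{sec:heur}
This section is motivation only and is not used in the proofs. In setting (I) the difference $z=y-\yb$ formally solves \eqref{eq:state} with
\[
b=-\frac{\xi-\xb}{y-\yb}\ge0 .
\]
If $|z|\ll r^2$, then $b=0$ where $\wb\gtrsim r^2$, and we may take $b\ge r^{-2}$ where $\wb=0$. In the layer between these two sets nothing is known about $b$ except its sign. In setting (B) the same role is played by the layer of width $r$ along $\partial D$, for every $r$ and however large $z$ is.

A solution of \eqref{eq:adj} that is concentrated in such a layer has a large gradient, so it is dissipated at the rate $r^{-2}$. Outside the layer it solves the backward heat equation, and smallness propagates to it from $\omega$. Suppose that smallness $e^{-s}$ in $\omega$ gives smallness $e^{-sr^\beta}$ at the edge of the layer. On a time interval of length $\tau$ we want to gain the factor $e^{-c\tau/r^2}$, which requires $sr^\beta\gtrsim\tau/r^2$. Localization in time requires $s\gg1/\tau$. The Lebeau--Robbiano iteration converges if $s$ is a smaller power of $1/r$ than the dissipation rate. These demands are compatible when $\beta<2$. Since $\wb$ is almost convex near its zeros, the noncoincidence set almost contains a half-space at every small scale, and any $\beta>1$ is available. We shall take
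\[
\beta=\tfrac54,\qquad \tau=r^{3/2},\qquad s=r^{-7/4}.
\]

\section{Preliminary Results}\label{sec:prel}

\subsection{Existence, Uniqueness and Regularity}\label{sec:known}
We use the following known facts.

\smallskip
(F1) Problem (I) has a unique solution \cite[Ch.~1]{Fri}. It is continuous in $\overline D\times(0,T]$, and up to $t=0$ if $y_0$ is continuous and vanishes on $\partial D$. It is locally in $W^{2,1}_p$ for all $p<\infty$, so $\xb=g\Ind_{\{\wb=0\}}$ a.e. If $z$ is the difference of two trajectories, then $|z|$ is a subsolution of the heat equation. Hence, with $\lambda_1$ the first Dirichlet eigenvalue of $D$,
\begin{equation}\label{eq:smooth}
\norm{z(t+h)}\le e^{-\lambda_1h}\norm{z(t)},\qquad \norm{z(t+h)}_{L^\infty}\le Ch^{-n/4}\norm{z(t)} .
\end{equation}

(F2) On interior cylinders, $|D^2\wb|+|\wb_t|$ is bounded in terms of $f$, $\psi$ and the supremum of $\wb$ on a larger cylinder \cite{CPS,PS}.

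\smallskip
(F3) Problem (B) has a unique solution in $C([0,T];L^2(D))$, and the $L^2$ distance between two trajectories does not increase \cite[Ch.~III]{Bre}. Let $j_\lambda(x,\cdot)$ be the Moreau envelope of $j(x,\cdot)$. Its derivative $j_\lambda'(x,\cdot)$ is nondecreasing and $\lambda^{-1}$-Lipschitz. As $\lambda\downarrow0$ the corresponding functionals increase to $\Phi$, so their resolvents converge \cite[Ch.~3]{Att}. Therefore, for fixed data, the solutions with $j_\lambda$ in place of $j$ converge in $C([0,T];L^2(D))$ to the solution with $j$ \cite[Thm.~3.16]{Bre}.

\subsection{Geometry of the Noncoincidence Set}

\begin{defn}\label{def:gauge}
Let $I$ be a compact interval. A function $d:\R^n\times I\to[0,\infty)$ that vanishes for $x\notin D$ is a \emph{gauge}, with constants $\Lambda\ge1$ and $\ell_R>0$ $(R\ge1)$, if
\begin{itemize}
\item[(G1)] $|d(x,t)-d(x',t')|\le\Lambda\big(|x-x'|+|t-t'|^{1/2}\big)$;
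\item[(G2)] if $d(x,t)>0$ and $0<\rho\le1/\Lambda$, then $\max_{\overline B_\rho(x)}d(\cdot,t)\ge\rho/\Lambda$;
\item[(G3)] if $0<d(x,t)\le\ell_R$, then $x$ lies in a closed ball of radius $R\,d(x,t)$ on which $d(\cdot,t)\ge d(x,t)/2$.
\end{itemize}
\end{defn}

The function $d_0$ is a gauge. Indeed, (G1) is clear and (G2) follows from the interior cone condition. For (G3), write $x=p+\ell e$, where $p$ is a nearest boundary point and $e$ is the inner normal at $p$. Since $\partial D$ is $C^1$, for small $\ell$ the set $\{x'\in B_{(2R+2)\ell}(p):(x'-p)\cdot e>\ell/2\}$ lies in $D$. Hence the ball $\overline B_{R\ell}(x+R\ell e)$ has the required property. \emph{In setting {\rm(B)} we always take $d=d_0$.}

In setting (I) we need a form of the almost convexity of \cite{Caf}. We include the proof, which is a blow-up argument of the kind used in \cite{CPS}.

\begin{lem}\label{lem:convex}
For $M_0\ge1$ there is a nondecreasing function $\sigma$ with $\sigma(0+)=0$ and the following property. Let $w\ge0$ satisfy $|D^2w|+|w_t|\le M_0$ in $B_{1/M_0}(x)\times(t-M_0^{-2},t+M_0^{-2})$. Let $\Delta w-w_t=g$ on $\{w>0\}$, with $\norm{g}_{C^1}\le M_0$. If $w(x,t)>0$, then $D^2w(x,t)\ge-\sigma(w(x,t))\,\mathrm{Id}$.
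\end{lem}

\begin{proof}
For $k\ge1$ let $\W_k$ be the class of functions $W\ge0$ on $B_k\times(-k^2,k^2)$ such that $W(0,0)=1$, $|D^2W|+|W_t|\le M_0$, and $\Delta W-W_t=G$ on $\{W>0\}$ for some $G$ with $|G|\le M_0$ and $|\nabla_{x,t}G|\le1/k$. Put $\mu_k=\sup_{\W_k}(\partial_{11}W(0,0))^-$. These numbers decrease to some $\mu\ge0$. If $w(x,t)=\ell^2$ is small, then $\ell^{-2}w(x+\ell\,\cdot,t+\ell^2\,\cdot)$ belongs to $\W_{1/(M_0\ell)}$. The classes are rotation invariant, so it suffices to show that $\mu=0$.

Suppose that $\mu>0$, and take $W_k\in\W_k$ with $\partial_{11}W_k(0,0)\to-\mu$. A subsequence converges locally uniformly to a function $W\ge0$ that is $C^{1,1}$ in $x$. By Schauder estimates the second space derivatives converge on $\{W>0\}$, and $\Delta W-W_t$ is constant there. Rescaling $W_k$ about any fixed point of $\{W>0\}$ gives elements of $\W_{k'}$ with $k'\to\infty$. Hence the caloric function $\partial_{11}W$ is at least $-\mu$ on $\{W>0\}$, with equality at the origin. By the strong minimum principle it equals $-\mu$ on the component of $\{W(\cdot,0)>0\}$ that contains $0$. So along the $x_1$-axis $W(\cdot,0)$ is a concave parabola until it vanishes, and it vanishes with nonzero slope. This is impossible for a nonnegative $C^1$ function.
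\end{proof}

\begin{lem}\label{lem:gauge}
Let $0<\eps_0\le1/64$, and let $\wb$ be defined and bounded for times within $\eps_0$ of $I$. Suppose that for $t\in I$
\begin{equation}\label{eq:H}
\wb>\eps_0\ \text{ if } d_0\le\eps_0,\qquad g\ge\eps_0\ \text{ if }\wb\le\eps_0,\qquad \Delta\wb\ge\eps_0\ \text{ if }0<\wb\le\eps_0 .
\end{equation}
Put $d_1=\min(\wb,\eps_0)^{1/2}$ in $D$ and $d_1=\eps_0^{1/2}$ outside $D$. Then $d=\min(d_0,d_1)$ is a gauge. Its constants depend only on $D$, $\eps_0$, $f$, $\psi$ and the bound for $\wb$.
\end{lem}

\begin{proof}
By (F2) and $\wb\ge0$, we have $|\nabla\wb|^2\le C\wb$ and $|\wb_t|\le C$ on $\{d_0\ge\eps_0/8\}$. Since $d_1$ is constant on $\{d_0\le\eps_0\}$, (G1) follows. If $d_0(x)\le\eps_0/2$, then $d_1$ is constant on $B_{\eps_0/2}(x)$, and (G2), (G3) at $x$ follow from the same properties of $d_0$. So let $d_0(x)>\eps_0/2$ and $\wb(x,t)=\ell^2>0$.

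Let $\rho\le\eps_0/4$. If $\wb(\cdot,t)>\eps_0$ somewhere in $\overline B_\rho(x)$, then (G2) is clear. Otherwise $\wb(\cdot,t)-\eps_0|\cdot-x|^2/(2n)$ is subharmonic in $B_\rho(x)\cap\{\wb>0\}$, positive at $x$, and nonpositive where $\wb=0$. It is therefore positive at some point of $\partial B_\rho(x)$, which gives (G2).

For (G3), choose a unit vector $e$ with $\nabla\wb(x,t)=|\nabla\wb(x,t)|e$. For small $\ell$ we have $\wb\le CR^2\ell^2$ on $\overline B_{R\ell}(x+R\ell e)$, and $D^2\wb=0$ a.e.\ on $\{\wb(\cdot,t)=0\}$. Lemma~\ref{lem:convex} gives, for $x'$ in this ball,
\[
\wb(x',t)\ge\ell^2+\nabla\wb(x,t)\cdot(x'-x)-\tfrac12\sigma(CR^2\ell^2)|x'-x|^2\ge\ell^2\big(1-2R^2\sigma(CR^2\ell^2)\big).
\]
The right-hand side is at least $\ell^2/4$ if $\ell$ is small in terms of $R$.
\end{proof}

The next lemma is used only for the last assertion of Theorem~\ref{thm:loc}. See \cite{LM} for related results on the singular set.

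\begin{lem}\label{lem:collapse}
Let $n\le2$, and suppose that $g>0$ on $\{\wb=0\}$ for times in a compact interval $I\subset(0,T)$. Then almost every $t\in I$ carries no collapse point.
\end{lem}

\begin{proof}
Let $\Sigma$ be the set of collapse points with $t\in I$. Put $q=(\wb_t)^-$ and
\[
q_h=h^{-1}\big(\wb(\cdot,t-h)-\wb(\cdot,t)\big)^+ .
\]
Where $q_h>0$ we have $\xb(\cdot,t-h)=0$. Hence Kato's inequality gives $(\partial_t-\Delta)q_h\le\sup|g_t|$. Let $A_\rho$ denote the mean value over the heat ball of radius $\rho$ \cite{Wat}. It is an average against a probability density that is positive a.e.\ in the heat ball. We have $q_h\le A_\rho q_h+C\rho^2$. Letting $h\to0$ gives $q\le A_\rho q+C\rho^2$ at every point of $\{\wb>0\}$. There $-\wb_t=g-\Delta\wb$, and $A_\rho q$ is continuous. Therefore
\begin{equation}\label{eq:mean}
g\le A_\rho q+C\rho^2\quad\text{on }\Sigma .
\end{equation}

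We claim that for every $R$ there is $h_R>0$ such that
\begin{equation}\label{eq:flat}
(x,t),(x',t')\in\Sigma,\quad |t-t'|\le h_R\quad\Longrightarrow\quad|t-t'|\le|x-x'|^2/R .
\end{equation}
Otherwise there are pairs in $\Sigma$ with $\rho_k^2:=t_k-t_k'\downarrow0$ and $|x_k-x_k'|^2<R\rho_k^2$. By (F2) we may assume that $\rho_k^{-2}\wb(x_k+\rho_k\cdot,t_k+\rho_k^2\cdot)\to W\ge0$ locally uniformly, and that $g(x_k,t_k)\to g_*>0$. Then $W(\cdot,-1)$ vanishes somewhere. By Lemma~\ref{lem:convex}, the rescaled functions $q$ are at most $g_*+o(1)$ a.e.\ on bounded sets. By \eqref{eq:mean}, their means over every fixed heat ball with vertex at the origin are at least $g_*-o(1)$. So they tend to $g_*$ locally in measure in $\{t<0\}$. Hence $W_t=-g_*$ there, and $W(\cdot,-1)\ge g_*$. This contradiction proves \eqref{eq:flat}.

We may assume that $|I|\le h_1$. Cover $D$ by $C\rho^{-n}$ sets of diameter $\rho$. The times of the points of $\Sigma$ above one such set differ by at most $\rho^2$. If $\rho^2\le h_R$, they therefore differ by at most $\rho^2/R$. So the set of collapse times has outer measure at most $C\rho^{2-n}/R\le C/R$, and $R$ is arbitrary.
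\end{proof}

\subsection{A Uniform Estimate for the Adjoint Problem}
We first prove a three-cylinder inequality. What matters is that the exponent is linear in $\theta$, and that the time interval may be short.

\begin{lem}\label{lem:three}
For $\kappa\in(0,1/4]$ there is $c_\kappa\in(0,1)$, and for $\theta\in(0,1/2]$ there is $L_0=L_0(n,\kappa,\theta)$, with the following property. Let $0<H\le\rho^2$, $|p'-p|\le\rho/4$ and $L\ge L_0\rho^2/H$. Suppose that
\begin{gather*}
u_t+\Delta u=0,\quad|u|\le1\quad\text{in }B_\rho(p)\times(t_0-H,t_0+H),\\
|u|\le e^{-L}\quad\text{in }B_{\kappa\rho}(p')\times(t_0-H,t_0+H).
\end{gather*}
Then $|u(x,t_0)|\le e^{-c_\kappa\theta L}$ for $|x-p|\le(1-\theta)\rho$.
\end{lem}

\begin{proof}
By scaling, let $\rho=1$, $p=0$, $t_0=0$ and $H\le1$. Assume first that $p'=0$. In this proof, norms and scalar products are those of $L^2(\R^{n+1})$, and $C$ depends on $n,\kappa,\theta$. Put
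\[
N=\frac{\kappa L}2,\qquad \alpha(x,t)=N\Big(\frac1{|x|}-1-\frac{8t^2}{\kappa H^2}\Big).
\]
Let $U$ be smooth and supported in $\{\kappa/2<|x|<1,\ |t|<H\}$. Then $e^\alpha(\partial_t+\Delta)(e^{-\alpha}U)=SU+AU$, where
\[
S=\Delta+|\nabla\alpha|^2-\alpha_t,\qquad A=\partial_t-2\nabla\alpha\cdot\nabla-\Delta\alpha .
\]
Since $\nabla\alpha_t=0$, integration by parts gives
\begin{align*}
2\ip{SU}{AU}&=\iint4D^2\alpha(\nabla U,\nabla U)+\big(4D^2\alpha(\nabla\alpha,\nabla\alpha)-\Delta^2\alpha+\alpha_{tt}\big)U^2\\
&\ge-4N\iint|x|^{-3}|\nabla U|^2+8N^3\iint|x|^{-7}U^2-CNH^{-2}\norm U^2 .
\end{align*}
Testing $SU$ with $|x|^{-3}U$ gives
\[
\iint|x|^{-3}|\nabla U|^2\le C\norm{SU}\norm U+N^2\iint|x|^{-7}U^2+CNH^{-1}\norm U^2 .
\]
Hence, if $L_0$ is large,
\begin{equation}\label{eq:carl}
\norm{SU+AU}^2\ge\norm{SU}^2+2\ip{SU}{AU}\ge\big(4N^3-CN^2H^{-1}-CNH^{-2}\big)\norm U^2\ge\norm U^2 .
\end{equation}

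Take $U=e^\alpha\chi u$ with $\chi=\chi_1(x)\chi_2(t/H)$. Here $\chi_1$ is supported in $\{\kappa/2<|x|<1-\theta/8\}$ and equals $1$ on $\{3\kappa/4\le|x|\le1-\theta/4\}$, while $\chi_2$ is supported in $(-3/4,3/4)$ and equals $1$ on $[-1/2,1/2]$. By interior gradient estimates, $F=(\partial_t+\Delta)(\chi u)$ satisfies $|F|\le C/H$. Its support is covered by three regions:
\begin{itemize}
\item $|x|\le3\kappa/4$, where $\alpha\le L$ and $|F|\le Ce^{-L}/H$;
\item $|t|\ge H/2$, where $\alpha\le0$;
\item $|x|\ge1-\theta/4$, where $\alpha\le\theta N/3$.
\end{itemize}
Thus $\norm{e^\alpha F}\le CH^{-1}e^{\theta N/3}$. On the set
\[
E=\{3\kappa/4\le|x|\le1-\theta/2,\ \ t^2\le\kappa\theta H^2/96\}
\]
we have $\chi=1$ and $\alpha\ge5\theta N/12$. So \eqref{eq:carl} gives $\norm u_{L^2(E)}\le CH^{-1}e^{-\theta N/12}$. By the interior $L^2$--$L^\infty$ estimate and $H^{-1}\le L$, for $\kappa\le|x|\le1-\theta$,
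\[
|u(x,0)|\le CL^{1+(n+2)/4}e^{-\kappa\theta L/24}\le e^{-\kappa\theta L/48}
\]
if $L_0$ is large. For $|x|<\kappa$ there is nothing to prove.

For general $p'$, apply the case just proved in $B_{3/4}(p')$, with $\theta=1/3$ and $H/2$ in place of $H$, about every time $|t|<H/2$. This gives $|u|\le e^{-\kappa L/144}$ on $B_{1/4}(0)\times(-H/2,H/2)$. A second application, in $B_1(0)$, completes the proof.
\end{proof}

\begin{defn}
In setting {\rm(B)}, every bounded $b\ge0$ is called \emph{$r$-admissible}. In setting {\rm(I)}, a bounded $b\ge0$ is \emph{$r$-admissible} for the gauge $d$ if $b=0$ where $d>r/8$, and $b\ge r^{-2}$ at the points of $D$ where $d=0$.
\end{defn}

\begin{lem}\label{lem:poinc}
There is $C=C(D,\Lambda)$ such that for $r\le1/C$, every $r$-admissible $b$, a.e.\ $t$ and all $\zeta\in X$,
\[
\norm\zeta^2\le C\int_{\{d(\cdot,t)>r\}}\zeta^2\,dx+Cr^2\Big(\norm{\nabla\zeta}^2+\int b\zeta^2\,dm\Big).
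\]
\end{lem}

\begin{proof}
Extend $\zeta$ to $\R^n$ by a bounded $H^1$ extension operator, and let $x\in\R^n$. Suppose first that $d(\cdot,t)=0$ on $B_r(x)$. In setting (B) this ball does not meet $D$, and in setting (I) we have $\zeta^2\le r^2b\zeta^2$ on $B_r(x)\cap D$. Otherwise, (G2) with $\rho=3\Lambda r$ and (G1) give a ball $B'\subset B_{5\Lambda r}(x)$ of radius $r/\Lambda$ on which $d>r$. Then Poincar\'e's inequality yields
\[
\int_{B_r(x)}\zeta^2\le C\int_{B_{5\Lambda r}(x)\cap\{d>r\}}\zeta^2+Cr^2\int_{B_{5\Lambda r}(x)}|\nabla\zeta|^2 .
\]
Integrate these bounds for $\int_{B_r(x)\cap D}\zeta^2$ with respect to $x$ and divide by $r^n$. The extension contributes a term $Cr^2\norm\zeta^2$, which is absorbed for small $r$.
\end{proof}

The next lemma is the key to all the main results.

\begin{lem}\label{lem:obs}
Fix constants $\Lambda$, $(\ell_R)$ and a continuous function $d_*\ge0$ on $\R^n$ that vanishes outside $D$. Assume that every component of $\{d_*>0\}$ meets $\omega$. Then there are $\eta,r_0,c_0,C_0>0$ with the following property. Let $d$ be a gauge on $I$ with these constants and with $|d-d_*|\le\eta$. Let $r\le r_0$, let $[t_1,t_2]\subset I$ with $t_2-t_1\ge r^{3/2}$, and let $b$ be $r$-admissible. Then every solution of \eqref{eq:adj} satisfies
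\begin{equation}\label{eq:obs}
\norm{\vp(t_1)}\le\delta_r\norm{\vp(t_2)}+K_r\norm\vp_{L^1(\omega\times(t_1,t_2))},
\end{equation}
where $\delta_r=\exp\big(-c_0(t_2-t_1)r^{-2}\big)$ and $K_r=\exp\big(C_0r^{-7/4}\big)$.
\end{lem}

\begin{proof}
\emph{Step 1. Choice of constants.} Put $\kappa=1/(16\Lambda^2)$, and fix $R\ge16\Lambda$ so large that
\begin{equation}\label{eq:R}
c_\kappa\Big(\frac R{8\Lambda}\Big)^{5/4}\ge8\Lambda R+1 .
\end{equation}
Let $\ell_0=\min(\ell_R,1/(\Lambda R))$. The set $\{d_*\ge\ell_0/2\}$ is a compact subset of $\{d_*>0\}$. Hence there are $\rho_0,\ell'>0$ and an integer $k_0$ such that each of its points is the end of a chain $x_0,\dots,x_{k_0}$ with
\[
B_{\rho_0}(x_0)\subset\omega,\qquad|x_{i+1}-x_i|\le\rho_0/4,\qquad d_*\ge2\ell'\ \text{ on every }B_{\rho_0}(x_i).
\]
Take $\eta=\min(\ell_0/2,\ell')$. Then $d\ge\ell'$ on all these balls, and every $x$ with $d(x,t)\ge\ell_0$ is the end of a chain. Below, $r$ is small in terms of these constants, and
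\[
\tau=r^{3/2},\qquad s=r^{-7/4},\qquad H_0=r^{13/8}.
\]

\emph{Step 2. Reduction.} By \eqref{eq:adj},
\begin{equation}\label{eq:energy}
\frac d{dt}\norm{\vp}^2=2\norm{\nabla\vp}^2+2\int b\vp^2\,dm\ge0 .
\end{equation}
It suffices to prove \eqref{eq:obs} for $t_2=t_1+\tau$. The general case follows, with $c_0/2$ in place of $c_0$, by applying it on $\lfloor(t_2-t_1)/\tau\rfloor$ consecutive intervals. Normalize $\norm{\vp(t_2)}=1$, so that $\norm{\vp(t)}\le1$ for all $t$. We may assume that
\begin{equation}\label{eq:small}
\norm\vp_{L^1(\omega\times(t_1,t_2))}\le e^{-C_0s},
\end{equation}
since otherwise \eqref{eq:obs} is trivial.

In $\{d>r/8\}$ we have $\vp_t+\Delta\vp=0$. By (G1) and interior estimates, there is $c\in(0,1)$ such that $u=cr^{n/2}\vp$ satisfies $|u|\le1$ where $d\ge r/4$ and $t\le t_2-r^2$. Put
\[
J_k=[\,t_1+\tau/4+kH_0,\ t_2-\tau/4-kH_0\,].
\]
We shall prove by induction on $k$ that
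\begin{equation}\label{eq:ind}
|u(x,t)|\le\exp\big(-s\,d(x,t)^{5/4}\big)\qquad\text{if }t\in J_k\text{ and }d(x,t)\ge\max(r,2^{-k}\ell_0).
\end{equation}

\emph{Step 3. The case $k=0$.} Consider one of the chains. By \eqref{eq:small} and the interior $L^1$--$L^\infty$ estimate,
\[
|u|\le Cr^{-n-2}e^{-C_0s}\le e^{-C_0s/2}\quad\text{on }B_{\rho_0/4}(x_0)\times(t_1,t_2-r^2).
\]
Apply Lemma~\ref{lem:three} successively in the balls $B_{\rho_0}(x_i)$, with $H=H_0$ and with the values $1/4$ and $1/2$ of its parameters $\kappa$ and $\theta$. Each application passes from $B_{\rho_0/4}(x_i)$ to $B_{\rho_0/4}(x_{i+1})$. It multiplies the exponent by $c_{1/4}/2$ and shortens the time interval by $H_0$ at each end. The condition on $L$ holds because $sH_0=r^{-1/8}$ is large. Also $k_0H_0+r^2<\tau/4$. This gives \eqref{eq:ind} for $k=0$, once $C_0$ is fixed large in terms of $k_0$ and $\max d_*+\eta$.

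\emph{Step 4. The inductive step.} Assume \eqref{eq:ind} for $k$. Let $t\in J_{k+1}$, and let $\ell=d(x,t)$ satisfy $\max(r,2^{-k-1}\ell_0)\le\ell\le\ell_0$. By (G3), $x$ lies in a ball $\overline B_{R\ell}(p)$ on which $d(\cdot,t)\ge\ell/2$. Put
\[
\rho=R\ell+\frac\ell{8\Lambda},\qquad\theta=\frac1{8\Lambda R+1},\qquad H=\min\Big(H_0,\frac{\ell^2}{64\Lambda^2}\Big).
\]
Then $|x-p|\le(1-\theta)\rho$. By (G1), $d\ge\ell/4\ge r/4$ on $B_\rho(p)\times(t-H,t+H)$. So $u$ solves the backward heat equation there, and $|u|\le1$.

By (G2) there is $p'$ with $|p'-p|\le\rho/4$ and $d(p',t)\ge\rho/(4\Lambda)$. On $B_{\kappa\rho}(p')\times(t-H,t+H)$, (G1) gives
\[
d\ge\frac\rho{4\Lambda}-\frac\rho{16\Lambda}-\frac\ell8\ge\frac{R\ell}{8\Lambda}\ge2\ell .
\]
By the inductive hypothesis, $|u|\le e^{-L}$ on this cylinder, with $L=s(R\ell/8\Lambda)^{5/4}$. Since $r\le\ell\le1$,
\[
LH/\rho^2\ge c\,s\,\ell^{-3/4}\min(H_0,\ell^2)\ge c\min(r^{-1/8},r^{-1/2})\ge L_0(n,\kappa,\theta).
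\]
Lemma~\ref{lem:three} and \eqref{eq:R} now give $|u(x,t)|\le e^{-c_\kappa\theta L}\le\exp(-s\ell^{5/4})$. This proves \eqref{eq:ind}.

\emph{Step 5. Dissipation.} Take $k=\lceil\log_2(\ell_0/r)\rceil$. Then $kH_0\le\tau/12$, so $J_k$ contains the middle third of $[t_1,t_2]$. Since $sr^{5/4}=r^{-1/2}$, \eqref{eq:ind} gives on this middle third
\[
\int_{\{d(\cdot,t)>r\}}\vp^2\,dx\le Cr^{-n}\exp(-2r^{-1/2}).
\]
By \eqref{eq:energy} and Lemma~\ref{lem:poinc}, on the same interval
\[
\frac d{dt}\norm\vp^2\ge\frac c{r^2}\Big(\norm\vp^2-Cr^{-n}\exp(-2r^{-1/2})\Big).
\]
We integrate and use $\tau/r^2=r^{-1/2}$:
\[
\norm{\vp(t_1)}^2\le\norm{\vp(t_1+\tau/3)}^2\le\exp(-cr^{-1/2}/3)+Cr^{-n}\exp(-2r^{-1/2})\le\exp(-2c_0\tau/r^2)
\]
for a suitable $c_0>0$ and small $r$. No constant in this proof depends on $b$.
\end{proof}

\subsection{Consequences for the Optimal Control Problem}

\begin{lem}\label{lem:fix}
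In the problem of Section~\ref{sec:ocp}, suppose that \eqref{eq:obs} holds for all $b\in\B$, and let $M=K_r\norm{z_0}$. Let $P(x,t,z)$ be measurable in $(x,t)$ and uniformly Lipschitz in $z$. Suppose that for every $(v,b)\in\U\times\B$ the state $z=z(\cdot\,;v,b)$ satisfies $P(\cdot,z)=b'z$ for some $b'\in\B$. Then there is $(v,b)\in\U\times\B$ whose state satisfies
\[
bz=P(\cdot,z),\qquad\norm{z(t_2)}\le\delta_r\norm{z_0}.
\]
\end{lem}

\begin{proof}
Give $\U\times\B$ the weak $L^2$ topology, in which it is compact, convex and metrizable. Let $(v_k,b_k)\to(v,b)$. The states $z_k$ are bounded in $L^2(X)\cap H^1(X')$. By the Aubin--Lions lemma and the inequality $\norm\zeta_{L^2(m)}^2\le C\norm\zeta\norm\zeta_{H^1}$, they are precompact in $L^2(dm\,dt)$. We can therefore pass to the limit in \eqref{eq:state}. By uniqueness,
\begin{equation}\label{eq:cont}
z_k\to z(\cdot\,;v,b)\ \text{ in }L^2(dm\,dt),\qquad z_k(t_2)\rightharpoonup z(t_2;v,b)\ \text{ in }L^2(D).
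\end{equation}

Fix $b\in\B$. By \eqref{eq:cont}, $\J(\cdot,b)$ has a minimizer $v_*\in\U$. Let $z$ be its state, and let $\vp$ solve \eqref{eq:adj} with $\vp(t_2)=z(t_2)$. The Fr\'echet differential of the quadratic functional $\J(\cdot,b)$ at $v_*$ is $h\mapsto2\int_{t_1}^{t_2}\!\int_\omega\vp h$. The optimality condition is thus
\[
\int_{t_1}^{t_2}\!\!\int_\omega\vp\,(v-v_*)\,dx\,dt\ge0\qquad(v\in\U),
\]
which means that $\int_{t_1}^{t_2}\!\int_\omega\vp v_*=-M\norm\vp_{L^1(\omega\times(t_1,t_2))}$. By duality and \eqref{eq:obs},
\[
\norm{z(t_2)}^2=\int_Dz_0\,\vp(t_1)\,dx-M\norm\vp_{L^1(\omega\times(t_1,t_2))}\le\delta_r\norm{z_0}\norm{z(t_2)} .
\]
Hence $\J(v_*,b)\le\delta_r^2\norm{z_0}^2$.

Now assign to $(v,b)$ the set of all $(v',b')\in\U\times\B$ such that
\[
\J(v',b)\le\delta_r^2\norm{z_0}^2,\qquad b'\,z(\cdot\,;v,b)=P\big(\cdot,z(\cdot\,;v,b)\big).
\]
This set is nonempty and convex. By \eqref{eq:cont}, the graph of the correspondence is closed. The Kakutani--Fan--Glicksberg theorem \cite{Gli} gives a fixed point, which is the required pair.
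\end{proof}

\section{Proofs of Main Results}\label{sec:proofs}

In Lemmas~\ref{lem:step} and~\ref{lem:iter} we make the following standing assumption. In setting (B), $I=[0,T]$ and $d=d_*=d_0$, so that Lemma~\ref{lem:obs} applies with constants depending only on $D$ and $\omega$. In setting (I), \eqref{eq:H} holds on $I$, and the gauge $d$ of Lemma~\ref{lem:gauge} satisfies the hypotheses of Lemma~\ref{lem:obs}. We take $r_0\le1$.

\begin{lem}\label{lem:step}
Let $r\le r_0$, $[t_1,t_2]\subset I$ and $r^{3/2}\le t_2-t_1\le1$. Let the state $y(t_1)$ be given, and put $z_0=y(t_1)-\yb(t_1)$. In setting {\rm(I)} assume also that
\begin{equation}\label{eq:smallz}
\norm{z_0}_{L^\infty}+K_r\norm{z_0}\le\eps_0r^2 .
\end{equation}
Then there is a control on $(t_1,t_2)$ with $|v|\le K_r\norm{z_0}$ and $\norm{y(t_2)-\yb(t_2)}\le\delta_r\norm{z_0}$.
\end{lem}

\begin{proof}
\emph{Setting} (B). Let $\yb_\lambda$ be the trajectory for $j_\lambda$ with $\yb_\lambda(t_1)=\yb(t_1)$. Apply Lemma~\ref{lem:fix} with
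\[
b_-=0,\qquad b_+=\lambda^{-1},\qquad P(x,t,z)=j_\lambda'(x,\yb_\lambda+z)-j_\lambda'(x,\yb_\lambda).
\]
We obtain a control with $|v_\lambda|\le K_r\norm{z_0}$. The function $y_\lambda=\yb_\lambda+z$ solves the problem for $j_\lambda$ with this control, starts from $y(t_1)$, and satisfies
\[
\norm{y_\lambda(t_2)-\yb_\lambda(t_2)}\le\delta_r\norm{z_0}.
\]
Along a sequence $\lambda\to0$, $v_\lambda$ converges weakly to some $v$ with the same bound. Let $\tilde y_\lambda$ solve the problem for $j_\lambda$ with control $v$ and the same initial value. By monotonicity, $\zeta_\lambda=y_\lambda-\tilde y_\lambda$ satisfies
\[
\frac12\norm{\zeta_\lambda(t)}^2+\int_{t_1}^t\norm{\nabla\zeta_\lambda}^2\le\int_{t_1}^t\!\int_\omega(v_\lambda-v)\zeta_\lambda .
\]
So $\zeta_\lambda$ is bounded in $L^2(H^1)$, and by the equation $\partial_t\zeta_\lambda$ is bounded in $L^2(H^{-1})$. Hence $\zeta_\lambda$ is precompact in $L^2(D\times(t_1,t_2))$, and the right-hand side tends to zero. Together with (F3), this gives $y_\lambda(t_2)\to y(t_2)$ and $\yb_\lambda(t_2)\to\yb(t_2)$, where $y$ is the solution for $j$ with control $v$.

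\emph{Setting} (I). Put $\eps=\eps_0r^2$. For $0<\lambda\le r^2$ define
\[
b_-=r^{-2}\Ind_{\{\wb=0\}},\qquad b_+=\lambda^{-1}\Ind_{\{\wb\le\eps\}},\qquad P(x,t,z)=\xb-\Big(\xb-\frac{\wb+z}\lambda\Big)^+ .
\]
Since $\eps\le r^2/64$, every $b\in\B$ is $r$-admissible. By the maximum principle and \eqref{eq:smallz}, all states satisfy $|z|\le\eps$. For such $z$ we have
\begin{itemize}
\item $P=0$ where $\wb>\eps$;
\item $P=-(\wb+z)^-/\lambda$ where $0<\wb\le\eps$;
\item $P=\min(g,z/\lambda)$ where $\wb=0$, and there $g/\eps\ge r^{-2}$.
\end{itemize}
In each case $P=b'z$ with $b_-\le b'\le b_+$. Lemma~\ref{lem:fix} gives a control $v_\lambda\in\U$ and a state $z_\lambda$ with $\norm{z_\lambda(t_2)}\le\delta_r\norm{z_0}$. The function $w_\lambda=\wb+z_\lambda$ solves
\[
\partial_tw_\lambda-\Delta w_\lambda=-g+v_\lambda\Ind_\omega+\xi_\lambda,\qquad\xi_\lambda=(\xb-w_\lambda/\lambda)^+ .
\]
It is nonnegative on the parabolic boundary. With $C_1=\sup|g|+M$, the right-hand side is positive where $w_\lambda<-C_1\lambda$. Hence $w_\lambda\ge-C_1\lambda$. It follows that $0\le\xi_\lambda\le\xb+C_1$ and $|\xi_\lambda w_\lambda|\le C\lambda$. Along a sequence $\lambda\to0$, the functions $v_\lambda$, $\xi_\lambda$ and $z_\lambda(t_2)$ converge weakly, and $z_\lambda$ converges strongly in $L^2$. The limit $y=\yb+z$ solves \eqref{eq:I1}--\eqref{eq:I2} and has the required properties.
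\end{proof}

\begin{lem}\label{lem:iter}
There are $r_1,C_2>0$, depending only on the constants of Lemma~\ref{lem:obs} and on $\eps_0$, with the following property. Let $r\le r_1$ and $[t_1,t_1+C_2r^{1/4}]\subset I$, and put $a=\norm{y(t_1)-\yb(t_1)}$. In setting {\rm(I)} assume that $a\le K_r^{-2}$. Then there is a control with $|v|\le K_ra$ such that $y=\yb$ at time $t_1+C_2r^{1/4}$.
\end{lem}

\begin{proof}
Put $A=8C_0/c_0$, $\varrho_k=2^{-k}r$ and $K^{(k)}=K_{\varrho_k}$. Note that $K^{(k+1)}\le(K^{(k)})^4$. The control is built in stages $k=0,1,\dots$. In stage $k$ we take $v=0$ for a time $\varrho_k$, and then apply Lemma~\ref{lem:step}, with $\varrho_k$ in place of $r$, for a time $A\varrho_k^{1/4}$. The total duration is $C_2r^{1/4}$ at most.

Let $a_k$ be the value of $\norm{y-\yb}$ at the start of stage $k$. The choice of $A$ gives $\delta_{\varrho_k}=(K^{(k)})^{-8}$. So, if the stages up to $k$ can be carried out,
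\begin{equation}\label{eq:rec}
(K^{(k+1)})^2a_{k+1}\le a_k\le a .
\end{equation}
In setting (B) every stage can be carried out. In setting (I), the assumption on $a$ and \eqref{eq:rec} give $a_k\le(K^{(k)})^{-2}$ inductively. By \eqref{eq:smooth}, the left-hand side of \eqref{eq:smallz} in stage $k$ is at most
\[
\big(C\varrho_k^{-n/4}+K^{(k)}\big)(K^{(k)})^{-2}.
\]
This is at most $\eps_0\varrho_k^2$ for all $k$ if $r_1$ is small. So again every stage can be carried out.

By \eqref{eq:rec}, $a_k\to0$ and the control in stage $k$ is bounded by $K^{(k)}a_k\le K_ra$. The solution for the concatenated control is continuous in $L^2(D)$. It therefore equals $\yb$ at the time at which the stages accumulate. After that time we take $v=0$.
\end{proof}

{\it Proof of Theorem~\ref{thm:B}}. Apply Lemma~\ref{lem:iter} with $t_1=0$ and $r=\min(r_1,C_2^{-4})\,T^4$. Then $K_r=e^{C/T^7}$, with $C$ depending only on $D$ and $\omega$. \qed

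\medskip
{\it Proof of Theorem~\ref{thm:loc}}. The function $\wb$ is continuous and is positive on $\partial D$. By (i), (iii) and compactness, \eqref{eq:H} holds for some $\eps_0$ on a small interval $I$ around $t_0$. Let $d$ be the gauge of Lemma~\ref{lem:gauge}, and put $d_*=d(\cdot,t_0)$. By (ii), every component of $\{d_*>0\}$ meets $\omega$. By (G1) we can shrink $I$, without changing the constants of the gauge, so that $|d-d_*|\le\eta$.

Fix $r\le r_1$ with $[t_0,t_0+C_2r^{1/4}]\subset I$, and put $\delta=K_r^{-2}$. Take $v=0$ until time $t_0$. By \eqref{eq:smooth}, $\norm{y(t_0)-\yb(t_0)}\le\norm{y_0-\yb_0}\le\delta$. Now apply Lemma~\ref{lem:iter}, and take $v=0$ afterwards.

If $\wb_t\ge0$, then $\Delta\wb=g+\wb_t\ge g$ on $\{\wb>0\}$, so (i) implies (iii). Finally, the times at which (i) holds form an open set, and the assertion for $n\le2$ follows from Lemma~\ref{lem:collapse}. \qed

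\medskip
{\it Proof of Theorem~\ref{thm:glob}}. (a)$\Rightarrow$(c). The uncontrolled problem is the gradient flow of a convex functional with minimizer $y_\infty$. By \cite[Thm.~3.2]{Bre},
\[
\norm{\yb(1+h)-\yb(1)}\le h\norm{\yb_0-y_\infty}.
\]
Let $y$ evolve without control. Apply \eqref{eq:smooth} to $\yb-y_\infty$, to $\yb(\cdot+h)-\yb$ and to $y-\yb$. For $t\ge2$ we obtain
\begin{equation}\label{eq:decay}
\norm{\yb(t)-y_\infty}_{L^\infty}+\norm{\yb_t(t)}_{L^\infty}+\norm{y(t)-\yb(t)}\le Ce^{-\lambda_1t}(1+\norm{y_0}+\norm{\yb_0}).
\end{equation}
Put $w_\infty=y_\infty-\psi$. Fix $\eps_0\le1/64$ such that $w_\infty>2\eps_0$ where $d_0\le\eps_0$, and $g\ge2\eps_0$ where $w_\infty\le2\eps_0$.

Let $0<\gamma\le\eps_0$. The right-hand side of \eqref{eq:decay} is at most $\gamma$ for $t\ge T_1$, where $T_1=C_\gamma\log(2+\norm{y_0}+\norm{\yb_0})$. Then \eqref{eq:H} holds on $I=[T_1+1,T_1+2]$. The constants of the gauge $d$ do not depend on $\gamma$, $y_0$ or $\yb_0$. Let $d_*$ be defined as $d$ is, with $w_\infty$ in place of $\wb$. Then $|d-d_*|\le\gamma^{1/2}$, and by (a) every component of $\{d_*>0\}$ meets $\omega$. Choose $r\le r_1$ with $C_2r^{1/4}\le1$, and then $\gamma\le\min(\eta^2,K_r^{-2})$. Lemma~\ref{lem:iter} gives a control with $y=\yb$ from time $T_1+2$ on.

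(c)$\Rightarrow$(b). Take $\yb_0=y_\infty$.

(b)$\Rightarrow$(a). Suppose that a component $O$ of $\{y_\infty>\psi\}$ does not meet $\omega$. Let $y_0=y_\infty+\zeta$, where $0\le\zeta\in C_c^\infty(O)$ is nonzero and arbitrarily small. For any control, $z=y-y_\infty$ is continuous and satisfies $z_t-\Delta z=\xi\ge0$ in $O$. On $\partial O$ we have $z\ge0$, because there either $y_\infty=\psi\le y$ or $y_\infty=y=0$. By the strong minimum principle, $z>0$ in $O$ for all $t>0$. So (b) fails.

It remains to prove the lower bound for the time. Let $B$ be a ball with closure in $D\setminus\overline\omega$. Let $e_B\ge0$ be its first Dirichlet eigenfunction, extended by zero, with eigenvalue $\mu$. Take $y_0=y_\infty+Ne_B$. For any control, $w=y-\psi$ is nonnegative and satisfies $w_t-\Delta w\ge-\sup_B|g|$ in $B$. By comparison, $w\ge Ne^{-\mu t}e_B-C$ in $B$, with $C$ independent of $N$ and $t$. Hence $y(T)=y_\infty$ requires $T\ge\mu^{-1}\log N-C'$. \qed

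\medskip
{\it Proof of Corollary~\ref{cor:bdry}}. The noncoincidence set in the hypothesis contains a collar of $\partial D$, and each of its components reaches $\Gamma$. So it has finitely many components. Choose a point of $\Gamma$ on the boundary of each, and push $\partial D$ outwards near these points. This gives a $C^1$ domain $\widetilde D\supset D$ with $\partial D\cap\widetilde D\Subset\Gamma$. Put $\omega=\widetilde D\setminus\overline D$.

Let $y$ evolve without control until the time at which Lemma~\ref{lem:iter} was applied above. By \eqref{eq:smooth}, after decreasing $\delta$ or $\gamma$, we have $|y-\yb|\le\eps_0$ at that time. Extend $z=y-\yb$ by zero to $\widetilde D$, and extend $b_\pm$ and $P$ by zero. In Lemma~\ref{lem:gauge}, keep $d_1$ and replace $d_0$ by the distance to $\R^n\setminus\widetilde D$. The same proof shows that $d$ is a gauge for $\widetilde D$, and every component of $\{d_*>0\}$ now meets $\omega$.

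The proofs of Lemmas~\ref{lem:step} and~\ref{lem:iter} therefore apply to $z$ in $\widetilde D$. On the intervals without control, $z$ is obtained from the same penalization with $v=0$. Its $L^2$ and $L^\infty$ norms do not increase there, and the second estimate in \eqref{eq:smooth} holds, because $zP\ge0$. Throughout, $|z|\le\eps_0$, so $w_\lambda\ge0$ on $\partial D$ and the bound $w_\lambda\ge-C_1\lambda$ in $D$ is unchanged. In $D$, the function $y=\yb+z$ solves \eqref{eq:I1}--\eqref{eq:I2} with $v=0$ and reaches $\yb$. Its boundary value is the trace of $z$, which is bounded and supported in $\Gamma$. \qed

\section{Conclusions}\label{sec:concl}
Treating the coincidence set as a component of the control vector, as is done for the Stefan free boundary in \cite{Abd,AG}, reduces the exact controllability of obstacle problems to an estimate for a family of linear adjoint problems. That estimate follows from interior propagation of smallness and the energy identity, so it is insensitive to the size of the penalization and to the roughness of the free boundary. For obstacles on the boundary, and for all monotone boundary laws, it gives global exact controllability in any time. For interior obstacles it gives local exact controllability and, for stationary data, a necessary and sufficient condition for global controllability.

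Three points are not settled here. For interior obstacles we have assumed $g>0$ on the coincidence set. For $n\ge3$ we do not know whether condition (iii) of Theorem~\ref{thm:loc} can be dropped for general trajectories in short time. Finally, the cost $e^{C/T^7}$ in Theorem~\ref{thm:B} is larger than the cost $e^{C/T}$ for the heat equation, and we do not expect it to be optimal.

\end{document}
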